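\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\uR}{\underline{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\et}{\text{\rm\'et}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Spec}{Spec}
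\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator*{\colim}{colim}

\title[A multiplicative spectral sequence for equivariant $K$-theory]
{A multiplicative motivic spectral sequence for equivariant $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the motivic filtration on the $K$-theory of schemes to a multiplicative filtration on the $K$-theory of algebraic stacks, natural for all morphisms. The resulting Atiyah--Hirzebruch spectral sequence converges strongly to $K$-theory itself, with no completion. This holds over any field or Dedekind domain, for stacks of finite type with nice stabilizers and arbitrary singularities, and for quotients of smooth schemes by arbitrary linear algebraic groups. The $E_2$-term is a motivic cohomology of Bredon type, with coefficients in the representation rings of diagonalizable groups. The construction rests on a descent theorem: the $K$-theory of such a stack is the homotopy limit of the $K$-theories of the families of torus orbits mapping to it.
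\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The algebraic $K$-theory of a scheme is the abutment of a spectral sequence starting from motivic cohomology. For smooth varieties this is due to Bloch--Lichtenbaum, Friedlander--Suslin \cite{FS} and Levine \cite{Le}. It was extended to singular schemes by Elmanto--Morrow \cite{EM} over a field, and by Bouis \cite{B1} in general. When a group $G$ acts on a scheme $Z$, one wants the same for equivariant $K$-theory, that is, for the $K$-theory of the stack $X=[Z/G]$.

One approach uses the Borel construction, as in the equivariant Chow groups of Totaro \cite{To} and Edidin--Graham \cite{EG}. It sees only the completion of $K(X)$ at the augmentation ideal. Elmanto, Kubrak and Sosnilo \cite{EKS} ask whether the motivic filtration extends to stacks. They construct a filtration of Borel type and identify its completion for stacks with nice stabilizers in characteristic zero. They also observe that a multiplicative filtration which puts $1-[L]$ in positive weight for every line bundle $L$ cannot be complete, even for $B\G_m$.

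A second approach is that of Levine and Serp\'e \cite{LS}. For a finite group of invertible order they obtain a spectral sequence from higher Chow groups with local coefficients to the uncompleted $K$-theory of coherent $G$-sheaves, and they suggest an extension to linear algebraic groups and to stacks. They show by an example that their filtration respects neither pull-backs nor products, even on smooth varieties. Equivariant motivic cohomology theories which do have pull-backs and products were defined by Heller--Voineagu--{\O}stv{\ae}r \cite{HVO} and Khan--Ravi \cite{KR}. These belong to $\A^1$-homotopy theory, and so cannot describe the $K$-theory of singular schemes.

We construct a spectral sequence which has products and all pull-backs, and which converges to $K$-theory itself. Let $k$ be a field or a Dedekind domain, and let $X$ be an algebraic stack of finite type over $k$ with separated diagonal. Suppose either that the stabilizers of $X$ are nice, or that $X$ is a smooth quotient stack. We obtain a strongly convergent multiplicative spectral sequence
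\begin{equation}\label{eq:ss}
E_2^{p,q}=H^{p-q}(X,\uR(-q))\Longrightarrow K_{-p-q}(X),
\end{equation}
natural for arbitrary morphisms of stacks (Theorem~\ref{thm:main} and Corollary~\ref{cor:ss}). For a scheme it is the spectral sequence of \cite{EM,B1}. The first hypothesis allows tame stacks, and actions of diagonalizable groups or of finite groups of invertible order on schemes with any singularities. The second allows reductive groups, unipotent groups and wild actions of finite groups.

The coefficients are defined as follows. We call a stack $O$ an \emph{orbit} if it is the quotient by a torus $T$ of a $T/D$-torsor over a connected derived affine scheme $Y$. Thus $O$ is locally of the form $Y\times BD$ with $D$ diagonalizable. If $R(D)$ is the representation ring and $\ZZ(j)$ is the motivic complex, then
\[
\uR(j)(X):=\lim_{O\to X}\ \ZZ(j)(Y)\otimes R(D).
\]
The whole representation ring has weight zero, which is how the obstructions of \cite{EKS} and \cite{LS} are avoided. For a torus action we express $\uR(j)$ through the Borel motivic cohomology of the fixed loci (Corollary~\ref{cor:chain}). Over $\CC$, with finite coefficients and in degrees at most $j$, it is then topological Bredon cohomology (Proposition~\ref{prop:top}). So \eqref{eq:ss} is an algebraic form of Segal's spectral sequence \cite{Se}.

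With this definition, products and pull-backs are automatic. What has to be proved is that $K(X)=\lim_{O\to X}K(O)$, and that the spectral sequence converges strongly although the limit is infinite. In topology, the first statement follows from the completion theorem for families of subgroups \cite{AHJM}, and the second is close to the vanishing lines of \cite{MNN}. Kan extension from abelian groups is also used to define equivariant elliptic cohomology \cite{GM}, and Kan extension from derived affine schemes is the method of \cite{EKS}. Our proof adapts the localization theorem of Segal \cite{Se} and Thomason \cite{Th2} to singular schemes, and uses a nilpotence argument in the manner of Quillen \cite{Q}. The passage from tori to general groups comes from lifting the push-forward along a flag bundle to a filtered map.

Some hypothesis on $X$ is necessary, and our coefficients involve only the diagonalizable subgroups of the stabilizers. Both points are discussed in Remark~\ref{rem:scope}.

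\section{$K$-theory and motivic cohomology of quotient stacks}

\subsection{Stacks}
We fix a field or Dedekind domain $k$. Rings are animated, schemes are derived, and all limits and fibre products are homotopy limits. This is needed even for classical $X$, because fixed loci have to be derived. Unless we say otherwise, schemes and algebraic stacks are almost of finite presentation over $k$, quasi-compact, and have quasi-compact separated diagonal. For $\Spec A$ this means that $\pi_0A$ is finitely generated over $k$ and each $\pi_iA$ is a finite $\pi_0A$-module. We write $K(X)$ for the non-connective $K$-theory of perfect complexes. A spectrum is \emph{$n$-connective} if $\pi_i=0$ for $i<n$.

\begin{defn}
A stack is \emph{nice} if the stabilizer of each geometric point is an extension of a finite \'etale group of invertible order by a group of multiplicative type. It is a \emph{quotient stack} if it has a representable morphism to some $B\GL_n$. It is \emph{admissible} if it is nice, or if it is a quotient stack smooth over $k$.
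\end{defn}

For example, $[Z/G]$ is admissible if $Z$ is smooth and $G\subset\GL_n$ is any flat closed subgroup.

The letter $T$ denotes a split torus, with character group $\Lambda$. A \emph{subgroup} $D\subset T$ is always the common kernel of a subgroup $\Lambda_D\subset\Lambda$. Thus $T/D$ is a torus with character group $\Lambda_D$, and $R(D)=\ZZ[\Lambda/\Lambda_D]$. Affine $T$-schemes correspond to $\Lambda$-graded algebras, and we regard characters as line bundles on $[Z/T]$. A $T$-scheme is \emph{locally affine} if it is separated and covered by invariant affine opens. Quasi-affine $T$-schemes are locally affine.

A \emph{Nisnevich square} on $X$ consists of an open $U\subset X$ and a representable \'etale map $V\to X$ which is an isomorphism over the reduced complement of $U$.

\begin{theorem}[{\cite{AHR,AHHR}, \cite[\S2]{KR}}]\label{thm:local}
A nice stack $X$ has a filtration by opens $\emptyset=U_0\subset\dots\subset U_m=X$, and Nisnevich squares $(U_{i-1},V_i)$ on $U_i$, such that the $V_i$ are nice quotient stacks. If $X$ is representable over $BT$, one can take $V_i=[Z_i/T]$ with $Z_i$ quasi-affine.
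\end{theorem}

Hence a statement compatible with Mayer--Vietoris sequences holds for nice stacks if it holds for nice quotient stacks. It holds for stacks representable over $BT$ if it holds for $[Z/T]$ with $Z$ affine.

On nice stacks, $K$ takes Nisnevich squares to cartesian squares \cite{KR}. It satisfies the projective bundle formula and \emph{blow-up excision}: the square formed by a quasi-smooth closed immersion, its derived blow-up and the exceptional divisor goes to a cartesian square \cite{Kh1}. On smooth stacks $K$ agrees with the $K$-theory of coherent sheaves. By localization and the projective bundle formula it is therefore invariant under torsors for vector bundles \cite{Th1,Kh2}.

\subsection{The motivic filtration for schemes}
We use the following results of Elmanto--Morrow, Bouis and Bouis--Kundu. Here $Y$ is any quasi-compact quasi-separated derived scheme.

\begin{theorem}\label{thm:input}
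There is a Nisnevich sheaf of filtered $E_\infty$-rings $Y\mapsto F^*(Y)$ with $F^j=K$ for $j\le0$, whose graded pieces $M^j(Y)=\ZZ(j)(Y)[2j]$ have these properties.
\begin{enumerate}
\item $M^0(Y)=R\Gamma_{\rm cdh}(Y,\ZZ)$. If $Y$ is noetherian of finite dimension, there is a $d$ such that $F^j(Y)$ is $(j-d)$-connective for all $j$.
\item There is a natural first Chern class $c(L)\in\pi_0M^1(Y)$, additive in $L$, for which $M$ satisfies the projective bundle formula.
\item $M$ satisfies blow-up excision.
\item On the category of maps of rings $A\to B$ with $1$-connective fibre, the functor $\fib(M^j(A)\to M^j(B))$ commutes with sifted colimits and has $(j-3)$-connective values.
\item On smooth $k$-schemes $M$ is classical motivic cohomology. In particular it is $\A^1$-invariant there, and $M^j(k)$ is connective.
\item If $m$ is invertible on $Y$, there is a natural map $\ZZ/m(j)(Y)\to R\Gamma_\et(Y,\mu_m^{\otimes j})$ whose cone lies in cohomological degrees $>j$.
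\end{enumerate}
\end{theorem}

See \cite[Theorems B--D and \S\S3--5]{B1}, \cite{B2} and, for (5), \cite{EM,BK}. Some of these statements are formulated there for classical schemes, so we indicate how the derived versions follow. There is a map $M\to M^{\rm TC}$ to the graded pieces of topological cyclic homology. Its fibre depends only on the classical truncation and is a cdh sheaf, and $M^{\rm TC}$ is assembled by limits from the complexes $R\Gamma(Y,\wedge^iL_{Y/\ZZ})$. These complexes satisfy the projective bundle formula and blow-up excision, by base change from the smooth case (compare \cite[\S9]{BL}). This gives (2) and (3). The fibre in (4) is rationally the relative term of $L\Omega^{<j}[2j-1]$. Modulo $p$ it is the relative term of syntomic cohomology $\mathbb F_p(j)[2j]$, and $\mathbb F_p(j)$ commutes with sifted colimits and lies in degrees $\le j+1$ \cite[\S5]{AMMN}. This gives (4) and extends the bound in (1).

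For a quasi-compact quasi-separated $T$-scheme $Z$ and $X=[Z/T]$, we define the \emph{Borel extension}
\[
F(X):=\lim_{Y\to X}F(Y)=\Tot F(Z\times T^\bullet),
\]
where $Y$ runs over affine schemes, and similarly $M(X)$. The equality holds because $T$-torsors are Zariski locally trivial. Zariski descent, (2) and (3) pass to the Borel extension by base change to the $Y$. Note that $F^0(X)$ is in general not $K(X)$.

\subsection{Line bundles}
In the next two lemmas $E$ is either $K$, on nice stacks, with $e(L)=1-[L]$, or $M$, on torus quotients, with $e(L)=c(L)$. We treat $M$ as a graded ring spectrum and write $\pi_nM=\bigoplus_j\pi_nM^j$. For a module $N$ we write $N/e$ for the cofibre of multiplication by $e$. We let $L^\times$ be the complement of the zero section in the total space of $L$. The first lemma is a twisted form of Bass's fundamental theorem.

\begin{lem}\label{lem:bass}
Let $L$ be a line bundle on $X$, and let $\Nil(L)$ be the cofibre of $E(X)\to E(L)$. There is an $E(X)$-linear decomposition, compatible with base change in $X$,
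\[
E(L^\times)\cong E(X)/e(L)\ \oplus\ \Nil(L)\ \oplus\ \Nil(L^{-1}).
\]
\end{lem}

\begin{proof}
The bundle $\P=\P(L\oplus\cO)$ is the union of $L$ and $L^{-1}$ along $L^\times$. So $E(L^\times)$ is the cofibre of $E(\P)\to E(L)\oplus E(L^{-1})$. The source is free on $1$ and $e(\cO(-1))$, and $\cO(-1)$ restricts on the two charts to the pull-backs of $\cO$ and $L$. Hence the map is the matrix $\left(\begin{smallmatrix}1&0\\1&e(L)\end{smallmatrix}\right)$ followed by the pull-back $E(X)^2\to E(L)\oplus E(L^{-1})$. The zero sections split the latter map.
\end{proof}

The second lemma is what one would deduce from Gysin maps (compare \cite{Ta}). We give a direct proof.

\begin{lem}\label{lem:zero}
Let $i:X_1\to X$ be the derived zero locus of a section $s$ of $L$. Then $e(L)^2$ kills the homotopy groups of $\fib(E(X)\to E(X_1))$.
\end{lem}

\begin{proof}
Let $t$ be the section of $\cO(1)$ on $\P^1$ vanishing at $0$. The blow-up $\widetilde X$ of $X\times\P^1$ along $X_1\times0$ is the stack of lines $\ell\subset L\oplus\cO(1)$ containing $(s,t)$. Its exceptional divisor $\widetilde X_1$ is $\P(L\oplus\cO)$ over $X_1$. The lines $L\oplus0$ and $\cO\cdot(s,1)$ define maps $\sigma_0,\sigma_\infty:X\to\widetilde X$ lying over $0$ and $\infty$. The line $0\oplus\cO(1)$ defines $\tau:X_1\times\P^1\to\widetilde X$. By the projective bundle formula, a class on a product with $\P^1$ has the same restriction to $0$ and to $\infty$.

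(a) \emph{The kernel of $i^*$ is killed by $e(L)$.} If $i^*x=0$, the class $y=e(\ell)x$ on $\widetilde X$ vanishes on $\widetilde X_1$. By excision it comes from $X\times\P^1$. Hence $e(L)x=\sigma_0^*y=\sigma_\infty^*y=0$.

(b) \emph{If $s=0$, then $e(L)$ kills the homotopy groups of the fibre.} Here $i$ has a section, so $i^*$ is injective. Also $\widetilde X\to X\times\P^1$ has a section, so $E(\widetilde X)\oplus E(X_1)\to E(\widetilde X_1)$ is onto on homotopy groups. For a class $z$ on $X_1$, write $e(\ell)z=y+z'$ on $\widetilde X_1$, with $y$ from $\widetilde X$ and $z'$ from $X_1$. Restricting to the two sections $\sigma_0i$ and $\tau|_{X_1\times0}$ of $\widetilde X_1$ and subtracting gives
\[
e(L)z=i^*\sigma_0^*y-(\tau^*y)|_{X_1\times0}=i^*\sigma_0^*y-(\tau^*y)|_{X_1\times\infty}=i^*(\sigma_0^*y-\sigma_\infty^*y).
\]

Now put $I(X')=\fib(E(X')\to E(X'\times_XX_1))$ for $X'$ over $X$. This presheaf of $E$-modules satisfies the projective bundle formula and blow-up excision, so (a) applies to it. As $s$ vanishes on $X_1$, (b) shows that $e(L)$ kills $\pi_*I(X_1)$. Thus $e(L)^2$ kills $\pi_*I(X)$.
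\end{proof}

Parts (2) and (3) of the next lemma are versions of results of Annala--Hoyois--Iwasa \cite{AHI}.

\begin{lem}\label{lem:borel}
Let $c_1,\dots,c_\rho$ be the Chern classes of a basis of $\Lambda$. Let $Z$ be a $T$-scheme and $X$ the quotient of a scheme by some torus.
\begin{enumerate}
\item $M([Z/T])/(c_1,\dots,c_\rho)$ is a retract of $M(Z)$. Each $M^j([Z/T])$ is obtained from $M^0(Z),\dots,M^j(Z)$ by finitely many extensions and retracts, naturally in $Z$. Here $Z$ need not be of finite type.
\item $M(X\times BT)=M(X)[c_1,\dots,c_\rho]$.
\item Let $L=N\otimes\chi^m$ on $X\times B\G_m$, where $N\in\Pic X$, $\chi$ is the standard character and $m\ne0$. Then $M(L^\times)=M(X\times B\G_m)/c(L)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $L$ is the first basis character, then $L^\times=[Z/T_1]$ with $T_1$ its kernel. Apply Lemma~\ref{lem:bass} and induction on $\rho$ and $j$, starting from $M^{-1}=0$.

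(2) We may take $T=\G_m$. For $L=\chi$ we have $L^\times=X$. The composite $M(X)\to M(X\times B\G_m)/c(\chi)\to M(X)$ is an equivalence and the second map is split injective. So both are equivalences, and $\Nil(\chi)=0$. Induction on the weight gives (2).

(3) A point of the total space $L$ is a triple $(x,\lambda,s)$, with $\lambda$ a line bundle and $s$ a section of $N_x\otimes\lambda^m$. A point of $[\A^1/\G_m]$ is a line bundle $\mu$ with a section $t$. Using the sign of $m$, define
\[
L\times[\A^1/\G_m]\to L,\qquad(x,\lambda,s;\mu,t)\mapsto(x,\lambda\otimes\mu^{\pm1},st^{|m|}).
\]
At $(\mu,t)=(\cO,1)$ this is the identity, and at $(\cO,0)$ it is the projection onto the zero section. We saw in (2) that $M(L\times[\A^1/\G_m])=M(L\times B\G_m)$, so these two maps agree on $M(L)$. Hence $\Nil(L)=0$, and likewise $\Nil(L^{-1})=0$.
\end{proof}

By (1), the $M^j([Z/T])$ are bounded below uniformly in $j$ when $Z$ is of finite type. Also, Theorem~\ref{thm:input}(4) holds for graded algebras and the functor $M^j([\Spec-/T])$, with the bound $-3$ in place of $j-3$. The proof of (1) applies equally to $M\otimes R$ for a free abelian group $R$, so Borel extension commutes with $\otimes R$.

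By (2), each $M^j(B\G_m)$ is connective. On stacks of finite type $F$ is complete, so the universal Chern class lifts to $\pi_0F^1(B\G_m)$. We fix a lift with $c(\cO)=0$. By completeness, the projective bundle formula, statement (3), and the identity $F(X\times BT)/(c_1,\dots,c_\rho)=F(X)$ then hold for $F$.

\section{Orbits and the motivic tower}

\subsection{Orbits}

\begin{defn}
A \emph{$T$-orbit} with \emph{base} $Y$ and \emph{stabilizer} $D$ is a $T/D$-torsor $P$ over a non-empty connected affine scheme $Y$, viewed as a $T$-scheme. An \emph{orbit} is a stack $O=[P/T]$, for some split torus $T$ and $T$-orbit $P$. Orbits form a full subcategory of stacks.
\end{defn}

The base $Y=\Spec\Gamma(O,\cO)$ is functorial in $O$. The category of perfect complexes on $O$ is a direct sum of copies of that of $Y$, indexed by $\Lambda/\Lambda_D$. So $K(O)$ is a free $K(Y)$-module on any set of coset representatives. The ring $R(O):=\ZZ[\Pic O/\Pic Y]=R(D)$ is functorial in $O$.

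\begin{lem}\label{lem:reflect}
Let $Z$ be a locally affine $T$-scheme. The limit of any presheaf on the orbits over $[Z/T]$ can be computed on the $T$-orbits over $Z$. An orbit which is affine over $BT$ comes from a $T$-orbit.
\end{lem}

\begin{proof}
Let $O\to BT$ be a morphism from an orbit with base $Y$. The $\chi\in\Lambda$ whose pull-back to $O$ comes from $Y$ form a subgroup $\Lambda_D$. The module $\Gamma(O,\chi)$ is invertible for these $\chi$ and zero for the others. So $P=\Spec\bigoplus_\chi\Gamma(O,\chi)$ is a $T$-orbit with base $Y$, and $O\to[P/T]$ is the universal map to a stack affine over $BT$. Gluing over opens of $Y$, every map $O\to[Z/T]$ over $BT$ factors uniquely through $[P/T]$. Thus the inclusion of the $T$-orbits over $Z$ has a left adjoint, and is cofinal.
\end{proof}

For a presheaf of spectra $E$ on orbits and a stack $X$, put
\[
E^\natural(X):=\lim_{O\to X}E(O).
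\]
We call $E$ a \emph{sheaf} if it satisfies descent for the coverings of $O$ pulled back from Nisnevich coverings of its base. For instance $K$ is a sheaf.

\begin{lem}\label{lem:formal}
Let $X'\to X$ be a morphism of stacks.
\begin{enumerate}
\item $E^\natural(X')=\lim_{O\to X}E^\natural(O\times_XX')$.
\item If every map from an orbit to $X$ lifts to $X'$, then $E^\natural$ satisfies \v Cech descent along $X'\to X$.
\item If $E$ is a sheaf, then $E^\natural$ takes Nisnevich squares to cartesian squares.
\end{enumerate}
\end{lem}

\begin{proof}
Let $h_X$ be the presheaf of spaces on orbits represented by $X$, so that $E^\natural(X)=\Hom(\Sigma^\infty_+h_X,E)$. The functor $h$ preserves fibre products, and colimits of presheaves are stable under base change. This gives (1) and (2).

By (1) it suffices to prove (3) for a square $(U,V)$ on an orbit $O=[P/T]$. Opens of $O$ come from its base $Y$, so $E^\natural$ satisfies Zariski descent on all stacks. Write $V=[W/T]$ with $W$ \'etale over $P$. The stabilizer of the action of $D$ on $W$ is an open subgroup of $D\times W$. Since $D$ is the product of a torus and a finite group scheme, the locus $W'$ where $D$ acts trivially is open. It contains the preimage of $O\setminus U$, and it descends to an \'etale algebraic space over $Y$. So $(U,[W'/T])$ is pulled back from a Nisnevich square on $Y$. Finally $V$ is the union of the opens $[W'/T]$ and $V\times_OU$.
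\end{proof}

We say that \emph{$K$ descends on $X$} if $K(X)\to K^\natural(X)$ is an equivalence.

\begin{lem}\label{lem:retract}
Suppose that $K$ descends on $X'$, and on $O\times_XX'$ for all orbits $O\to X$. Let $E$ be a presheaf on the category formed by $X$ and the orbits over $X$ which is a retract of $K(-\times_XX')$. Then $E(X)=\lim_{O\to X}E(O)$. If $X=[Z/T]$ with $Z$ affine, the hypothesis is needed only for $T$-orbits.
\end{lem}

\begin{proof}
For $K(-\times_XX')$ itself this follows from Lemmas~\ref{lem:formal}(1) and~\ref{lem:reflect}. A retract of an equivalence is an equivalence.
\end{proof}

\subsection{The tower}

\begin{defn}
For a stack $X$, set
\begin{align*}
\Fil^jK(X)&:=\lim_{O\to X}\ F^j(Y)\otimes_{K(Y)}K(O),\\
\uR(j)(X)&:=\lim_{O\to X}\ \ZZ(j)(Y)\otimes R(O),
\end{align*}
where $Y$ is the base of $O$. The cohomology groups $H^i(X,\uR(j))$ of $\uR(j)(X)$ are the \emph{Bredon motivic cohomology groups} of $X$.
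\end{defn}

\begin{prop}\label{prop:tower}
$\Fil^*K$ is a presheaf of complete filtered $E_\infty$-rings on all stacks, and takes Nisnevich squares to cartesian squares. We have $\Fil^jK=K^\natural$ for $j\le0$ and $\gr^jK=\uR(j)[2j]$. On schemes, $\Fil^*K=F^*$.
\end{prop}

\begin{proof}
On an orbit, $\Fil^*K(O)$ is a filtered $E_\infty$-ring whose underlying module is a direct sum of copies of $F^*(Y)$. So it is a sheaf, and it is complete by Theorem~\ref{thm:input}(1). Since $K(O)$ is free, the tensor product is unchanged when $K(Y)$ and $K(O)$ are replaced by their connective covers. The ring $\tau_{\ge0}K(Y)$ acts on $M(Y)$ through $\tau_{\ge0}M^0(Y)=\ZZ$, and $\ZZ\otimes_{\tau_{\ge0}K(Y)}\tau_{\ge0}K(O)=R(O)$. Thus $\gr^jK(O)=M^j(Y)\otimes R(O)$, naturally in $O$. Now pass to the limit and use Lemma~\ref{lem:formal}. The last claim is Lemma~\ref{lem:reflect} for $T=1$, together with Zariski descent.
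\end{proof}

We call a graded or filtered spectrum $N^*$ \emph{bounded} if the connectivity of $N^j$ tends to infinity with $j$. A bounded filtration is complete, and a complete filtration with bounded graded pieces is bounded. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ be an admissible stack over a field or a Dedekind domain.
\begin{enumerate}
\item The map $K(X)\to\lim_{O\to X}K(O)=\Fil^0K(X)$ is an equivalence.
\item For all $n$ and $j$ there is a $j'\ge j$ such that $\pi_n\Fil^{j'}K(X)\to\pi_n\Fil^jK(X)$ is zero.
\item If $X$ is representable over $BT$, then $\Fil^*K(X)$ is bounded.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:ss}
For admissible $X$ there is a multiplicative spectral sequence
\[
E_2^{p,q}=H^{p-q}(X,\uR(-q))\Longrightarrow K_{-p-q}(X),
\]
natural for all morphisms of admissible stacks. It converges strongly: each $E_r^{p,q}$ is constant for large $r$, and the $E_\infty^{p,q}$ are the graded pieces of a finite filtration on $K_{-p-q}(X)$.
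\end{cor}

\begin{proof}
Take the spectral sequence of the filtered ring $\Fil^*K(X)$. By (1) and (2) the induced filtration on $K_n(X)$ is finite. By (2) again, there is for each $n$ and $j$ a page such that a class in $\pi_n\gr^j$ surviving to it has zero boundary in $\pi_{n-1}\Fil^{j+1}$, and so lifts to $\pi_n\Fil^j$. Only finitely many differentials enter a given term, as $\gr^j=0$ for $j<0$.
\end{proof}

The next section studies fixed loci and computes the $E_2$-term for a torus action. In Section~\ref{sec:flag} we reduce Theorem~\ref{thm:main} to affine $T$-schemes, and Section~\ref{sec:torus} treats that case.

\begin{rem}
The example of \cite[\S4]{LS} is $X=[\A^1/\mu_2]$ over a field. If $\sigma$ is the sign character, the origin has class $1-\sigma$. It has codimension one, but $(1-\sigma)^2=2(1-\sigma)\ne0$. By Lemma~\ref{lem:homotopy} below, $\uR(j)(X)=\ZZ(j)(k)\otimes R(\mu_2)$, so in our filtration this class has weight zero. In general $H^0(X,\uR(0))=\lim_OR(O)$, and Corollary~\ref{cor:ss} shows that the kernel of $K_0(X)\to\lim_OR(O)$ is a nilpotent ideal.
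\end{rem}

\begin{rem}\label{rem:scope}
(a) Theorem~\ref{thm:main}(1) fails for $X=B\G_a\times\Spec\QQ[\epsilon]/(\epsilon^2)$, which is neither nice nor smooth. Indeed, a map from an orbit to $X$ factors uniquely through the base, so $K^\natural(X)$ is the Kan extension from affine schemes. The augmentation ideal acts by zero, and the counterexample to the completion theorem in \cite{EKS} says that $K^\natural(X)\ne K(X)$.

(b) For a non-abelian finite group $G$, the $E_2$-term for $BG$ is a derived limit over the abelian subgroups, as in \cite{MNN}. If $k$ is a field containing a primitive $N$-th root of unity, one may add to the orbits all $Y\times BH$ with $H$ finite of order dividing $N$. The same formula then defines a complete multiplicative filtration, equal to $F^*(Y)\otimes R(H)$ on $Y\times BH$. By Theorem~\ref{thm:main}(1) and transitivity of Kan extensions, it too is a filtration of $K(X)$ for admissible $X$. We do not prove strong convergence for this variant.
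\end{rem}

\section{Fixed loci and the local coefficients}

\subsection{Concentration}
Let $D\subset T$ be a subgroup. The inclusion of affine $T/D$-schemes into affine $T$-schemes has a right adjoint $Z\mapsto Z^D$, the \emph{derived fixed locus}. On graded algebras this functor preserves colimits. It sends the free algebra on a generator of weight $\chi$ to itself if $\chi\in\Lambda_D$, and to $k$ otherwise. Thus it deletes the cells with weight outside $\Lambda_D$. It follows that it preserves almost finite presentation, and maps with $1$-connective fibre, since these are the maps obtained by attaching cells of dimension at least two. It also preserves smoothness and commutes with restriction to invariant opens, so it extends to locally affine $T$-schemes. We have $(Z^D)^{D'}=Z^{DD'}$.

\begin{prop}\label{prop:conc}
Let $E$ be $K$ or $M$, let $Z$ be a locally affine $T$-scheme, and let $C\subset T$ be a subgroup. Then each homotopy group of
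\[
\fib\bigl(E([Z/T])\to E([Z^C/T])\bigr)
\]
is killed by a finite product of classes $e(\chi)$ with $\chi\notin\Lambda_C$.
\end{prop}

\begin{proof}
Call a module negligible if such a product kills it. Negligible modules are closed under subquotients and extensions. By Mayer--Vietoris we may take $Z=\Spec A$. Write $\Theta(A)$ for the fibre.

Suppose first that $Z$ is the derived zero locus of homogeneous polynomials $f_1,\dots,f_b$ in a representation $\Spec k[x_1,\dots,x_a]$. Let $Z'$ be the zero locus of those $f_i$ whose weight lies in $\Lambda_C$. Then $Z$ is cut out of $Z'$ by the other $f_i$, and $Z^C$ is cut out of $Z'$ by the $x_i$ with weight outside $\Lambda_C$. By Lemma~\ref{lem:zero}, both restrictions from $Z'$ have fibres with negligible homotopy groups. Hence so does $\Theta(A)$.

In general, choose a map $A_0\to A$ with $1$-connective fibre and with $A_0$ of the form just treated. Let $A_\bullet$ be its \v Cech nerve, $A_s=A_0\times_A\dots\times_AA_0$. Then $|A_\bullet|=A$, each $A_s$ is almost of finite presentation, and each $A_s\to A$ has $1$-connective fibre. The same is true after taking fixed loci. We claim that
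\[
|\Theta(A_\bullet)|=\Theta(A),\qquad\pi_t\Theta(A_s)=\pi_t\Theta(A)\quad\text{for }t\le-5.
\]
For $M$ this is the graded form of Theorem~\ref{thm:input}(4). For $K$, the characters generate the perfect complexes on $[Z/T]$. So $K([Z/T])$ is the filtered colimit, over finite sets of characters, of the $K$-theories of the connective matrix rings $(A_{\chi-\psi})_{\chi,\psi}$. For connective ring spectra, the groups $K_i$ with $i\le1$ depend only on $\pi_0$ \cite[\S9]{BGT}. Also $K$ commutes with the realization of a simplicial ring with constant $\pi_0$, because $B\GL$ and the plus construction do. This proves the claim.

The spectral sequence of the realization now gives $\pi_n\Theta(A)$ a finite filtration by subquotients of $\pi_n\Theta(A_0)$ and of the $\pi_{n-s}\Theta(A_s)$ with $1\le s\le n+4$. The proposition follows by induction on $n$, for all $A$ at once. The induction starts because only $A_0$ occurs when $n\le-4$.
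\end{proof}

\subsection{The $E_2$-term for a torus action}
Let $Z$ be a locally affine $T$-scheme. A set $\cL$ of subgroups is \emph{adapted} to $Z$ if every subgroup $D$ lies in a smallest member $\overline D$ of $\cL$, and $Z^{\overline D}=Z^D$. The set of all subgroups is adapted to any $Z$. If $Z=\Spec A$ and $A$ has finitely many cells, the intersections of the kernels of their weights form a finite adapted set.

From now on $h_Z$ denotes the presheaf on $T$-orbits represented by $Z$. Let $u_D$ be the presheaf which is a point on the $T$-orbits with stabilizer contained in $D$, and is empty on the others.

\begin{prop}\label{prop:chain}
If $\cL$ is adapted to $Z$, then
\[
h_Z=\colim_{D_0\subsetneq\dots\subsetneq D_s}h_{Z^{D_s}}\times u_{D_0},
\]
the colimit being over the non-empty finite chains in $\cL$, ordered by reverse inclusion.
\end{prop}

\begin{proof}
Evaluate at a $T$-orbit $P$ with stabilizer $D$. Only the chains in $\cL_{\ge\overline D}$ contribute. The last vertex map is cofinal, so the colimit is that of $h_{Z^{D'}}(P)$ over $D'\in(\cL_{\ge\overline D})^{\rm op}$. This is $h_{Z^{\overline D}}(P)=h_{Z^D}(P)=h_Z(P)$.
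\end{proof}

Suppose that $D$ acts trivially on $W$. A $T$-orbit $P\to W$ with stabilizer contained in $D$ maps universally to one with stabilizer exactly $D$, namely the spectrum of the $\Lambda_D$-graded part of its coordinate ring. The latter orbits are the same as connected affine schemes over $[W/(T/D)]$. Choosing representatives for $\Lambda/\Lambda_D$, we find:
\begin{equation}\label{eq:sections}
\parbox{0.8\textwidth}{the sections of $\Fil^*K$ on $h_W\times u_D$ are the value on $[W/(T/D)]$ of the Borel extension of $\bigoplus_{\Lambda/\Lambda_D}F^*$.}
\end{equation}
Their graded pieces are $M^j([W/(T/D)])\otimes R(D)$. This gives

\begin{cor}\label{cor:chain}
If $\cL$ is adapted to $Z$, then
\[
\gr^jK([Z/T])=\lim_{D_0\subsetneq\dots\subsetneq D_s}M^j([Z^{D_s}/(T/D_0)])\otimes R(D_0).
\]
\end{cor}

\begin{prop}\label{prop:top}
Let $k=\CC$, let $T_c\subset T(\CC)$ be the maximal compact subgroup, and let $m\ge1$. For a locally affine $T$-scheme $Z$ there is a natural map
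\[
H^i([Z/T],\uR(j)/m)\to H^i_{T_c}(Z(\CC);R/m)
\]
to Bredon cohomology with coefficients in the representation rings modulo $m$. It is bijective for $i\le j$ and injective for $i=j+1$.
\end{prop}

\begin{proof}
Let $\beta(Z)$ be the Bredon cochain complex. For a $T$-orbit $P$, Artin's comparison theorem gives $\beta(P)=R\Gamma_\et(Y,\ZZ/m)\otimes R(D)$. By Theorem~\ref{thm:input}(6) we get a map $\uR(j)([Z/T])/m\to\lim_{P\to Z}\beta(P)$ with cone in degrees $>j$. It remains to identify this limit with $\beta(Z)$.

The proof of Proposition~\ref{prop:chain}, with topological orbits, writes $Z(\CC)$ as the homotopy colimit of the $T_c$-spaces $Z^{D_s}(\CC)\times E(T/D_0)$. Both $E(T/D_0)$ and, after sheafification, $u_{D_0}$ are realizations of the \v Cech nerve of $T/D_0$. So it suffices to treat the schemes $Z^{D_s}\times(T/D_0)^a$ with $a\ge1$. These are Zariski locally $T$-orbits, for which there is nothing to prove.
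\end{proof}

\subsection{The layers}
Let $\cL$ be any finite set of subgroups. For $D\in\cL$ put
\[
\Phi_D(Z):=\fib\Bigl(M([Z^D/(T/D)])\to\lim_{D'\in\cL_{>D}}M([Z^{D'}/(T/D)])\Bigr).
\]
Remove the elements of $\cL$ one at a time, always choosing a minimal one. Removing $D$ deletes exactly the chains which begin with $D$. So the limit over chains in $\cL$ appearing in Corollary~\ref{cor:chain} has a finite filtration with layers $\Phi_D(Z)\otimes R(D)$.

\begin{prop}\label{prop:layers}
If $\cL$ is finite and adapted to $Z$, then each $\Phi_D(Z)$ is bounded. Hence $\gr^*K([Z/T])$ is bounded.
\end{prop}

\begin{proof}
Let $C\supsetneq D$ be any subgroup. We first note that $\Phi_D(Z^C)=0$. Indeed $(Z^C)^{D'}=Z^{\overline{CD'}}$, and the map $D'\mapsto\overline{CD'}$ is left adjoint to the inclusion $\cL_{\ge\overline C}\subset\cL_{>D}$. So the limit in the definition of $\Phi_D(Z^C)$ can be taken over $\cL_{\ge\overline C}$, where it equals $M([Z^C/(T/D)])$.

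Through Chern classes, $\pi_n\Phi_D(Z)$ is a module over the polynomial ring $\operatorname{Sym}_\ZZ\Lambda_D$. Apply Proposition~\ref{prop:conc}, for the torus $T/D$, to each term of $\Phi_D(Z)\to\Phi_D(Z^C)=0$. It shows that the annihilator of $\pi_n\Phi_D(Z)$ contains a product of elements of $\Lambda_D\setminus\Lambda_C$. Let $\mathfrak p$ be a prime containing the annihilator. If the subgroup $\mathfrak p\cap\Lambda_D$ were proper, it would be $\Lambda_C$ for some $C\supsetneq D$, a contradiction. So the Chern classes $c_1,\dots,c_\rho$ of a basis of $\Lambda_D$ act nilpotently on each $\pi_n\Phi_D(Z)$.

Put $N_i=\Phi_D(Z)/(c_1,\dots,c_i)$. All $N_i^j$ are bounded below uniformly in $j$, and $c_i$ acts nilpotently on each $\pi_nN_{i-1}$. By Lemma~\ref{lem:borel}(1) and Theorem~\ref{thm:input}(1), $N_\rho$ is bounded. If $N_i$ is bounded, then $c_i:\pi_nN_{i-1}^{j-1}\to\pi_nN_{i-1}^j$ is onto for large $j$. Nilpotence then forces $\pi_nN_{i-1}^j=0$ for large $j$, so $N_{i-1}$ is bounded. By descending induction $N_0$ is bounded.
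\end{proof}

\section{Flag bundles and reduction to the torus}\label{sec:flag}

In this section we deduce Theorem~\ref{thm:main} from the following special case. Its proof in Section~\ref{sec:torus} does not use the present section.

\begin{theorem}\label{thm:torus}
If $Z$ is an affine $T$-scheme, then $K$ descends on $[Z/T]$ and $\Fil^*K([Z/T])$ is bounded.
\end{theorem}

By Theorem~\ref{thm:local}, both conclusions then hold for every stack representable over $BT$. In particular they hold for every stack representable over an orbit.

We write $\Fl(V)$ for the bundle of complete flags in a vector bundle $V$. For a filtered module $N$ we put $N\langle i\rangle^j=N^{j-i}$. Thus maps of filtered $F(Y)$-modules from $F(Y)\langle i\rangle$ to $N$ form the spectrum $N^i$.

\begin{lem}\label{lem:generation}
For each $n$ there is an $r\ge0$ with the following property. Let $O$ be an orbit with base $Y$, and let $V$ be a direct sum of $n$ line bundles on $O$. Then $\Fil^*K(\Fl(V))$ lies in the localizing subcategory of filtered $F(Y)$-modules generated by the $F(Y)\langle i\rangle$ with $i\le r$.
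\end{lem}

\begin{proof}
Let $T=\G_m^n$ act on the flag variety $W$ of $k^n$. It is covered by invariant affine spaces, so it has a finite adapted set $\cL$. For $D_0\in\cL$ put $T'=T/D_0$, let $c_1,\dots,c_\rho$ be the Chern classes of a basis of its characters, and set
\[
\Phi=\fib\Bigl(F([W^{D_0}/T'])\to\lim_{D'\in\cL_{>D_0}}F([W^{D'}/T'])\Bigr).
\]
Each $W^{D'}$ is a disjoint union of products of flag varieties of representations of $T'$. By the projective bundle formula, $\Phi$ is a perfect $F(BT')$-module. It is complete, so it is bounded by Proposition~\ref{prop:layers}. Hence $\Phi[c_i^{-1}]=0$, and by compactness a power $c_i^N$ is null on $\Phi$. So $\Phi$ is a retract of $\Phi/(c_1^N,\dots,c_\rho^N)$. It therefore lies in the thick subcategory generated by the modules
\begin{equation}\label{eq:cells}
\bigl(F(BT')/(c_1,\dots,c_\rho)\bigr)\langle i\rangle,\qquad i\le r_0,
\end{equation}
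for some $r_0\ge0$. We choose one $r_0$ for all $D_0\in\cL$, and put $r=r_0+n$.

Now $O$ is affine over some $BT_1$, and $V$ gives a map $O\to BT$. Put $\widetilde T=T_1\times T$. By Lemma~\ref{lem:reflect}, $O=[P/\widetilde T]$ for a $\widetilde T$-orbit $P$, with stabilizer $D$ say. Then $\Fl(V)=[(P\times W)/\widetilde T]$. Apply Proposition~\ref{prop:chain} to the $\widetilde T$-scheme $W$ and the subgroups $T_1\times D_0$, and multiply by $h_P$. Filtering by the first member of the chain gives a finite filtration of $\Fil^*K(\Fl(V))$ with one layer for each $D_0\in\cL$.

Fix $D_0$, and put $D_1=D\cap(T_1\times D_0)$ and $Q=[P/(\widetilde T/D_1)]$. Then $h_P\times u_{T_1\times D_0}=h_P\times u_{D_1}$. By \eqref{eq:sections}, the layer is formed like $\Phi$, but with the stacks $[W^{D'}/T']\times_{BT'}Q$ and the Borel extension of a direct sum of copies of $F$. For a single copy of $F$, the projective bundle formula shows that this construction yields
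\[
\Psi=\Phi\otimes_{F(BT')}F(Q).
\]
So there is a map from a direct sum of copies of $\Psi$ to the layer, and it is an equivalence on graded pieces. We claim that $\Psi$ lies in the thick subcategory generated by the $F(Y)\langle i\rangle$ with $i\le r$. Granting this, $\Psi$ is bounded and the direct sum is complete. The layer is also complete, so the map is an equivalence and the lemma follows.

The stack $Q$ is an orbit with base $Y$, and its stabilizer $D/D_1$ embeds in $T'$. So $Q$ comes from a $T'$-orbit. Choose a basis $\chi_1,\dots,\chi_\rho$ of the characters of $T'$ such that $\chi_1^{m_1},\dots,\chi_a^{m_a}$, with $m_i>0$, is a basis of those trivial on $D/D_1$. Then $Q$ is the fibre product over $Y\times BT'$ of the $L_i^\times$, where $L_i=N_i\otimes\chi_i^{m_i}$ for suitable $N_i\in\Pic Y$. The filtered form of Lemma~\ref{lem:borel}(3), applied to one factor $B\G_m$ at a time, gives
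\[
F(Q)=F(Y\times BT')/(c(L_1),\dots,c(L_a)).
\]
Since $F(Y\times BT')/(c_1,\dots,c_\rho)=F(Y)$ and $a\le n$, the module $F(Q)/(c_1,\dots,c_\rho)$ is finitely built from the $F(Y)\langle i\rangle$ with $0\le i\le n$. Together with \eqref{eq:cells} this proves the claim.
\end{proof}

\begin{prop}\label{prop:transfer}
Let $V$ be a vector bundle of rank $n$ on a stack $X$, and let $r$ be as in Lemma~\ref{lem:generation}. Then $\Fil^jK(X)\to\Fil^{j-r}K(X)$ factors through $\Fil^jK(\Fl(V))$.
\end{prop}

\begin{proof}
On the category of orbits over $X$, consider modules over the presheaf of filtered rings $O\mapsto F(Y)$. Put
\[
\cF(O)=\Fil^*K(O),\qquad\cP(O)=\Fil^*K(\Fl(V|_O)),\qquad\cK(O)=K(O),
\]
the last with the constant filtration. Let $\cN$ be the cofibre of $\cF\langle r\rangle\to\cK$. It is a sheaf, and $\cN^i=0$ for $i\le r$.

We claim that $\Hom(\cP,\cN)=0$. The orbits on which $V$ is a sum of line bundles form a covering sieve. As $\cN$ is a sheaf, the mapping spectrum can be computed on this sieve. There it is a limit, over arrows $O'\to O$, of the spectra $\Hom_{F(Y)}(\cP(O),\cN(O'))$. These vanish by Lemma~\ref{lem:generation}. Likewise $\Hom(\cF,\cN)=0$, since $\cF(O)$ is a sum of copies of $F(Y)$.

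By Theorem~\ref{thm:torus}, $\cP^j(O)=K(\Fl(V|_O))$ for $j\le0$. Push-forward along $p:\Fl(V|_O)\to O$ is linear and commutes with base change, so it defines a map $\cP\to\cK$. By the claim this lifts to $\cP\to\cF\langle r\rangle$. Since $p_*\cO=\cO$, the composite $\cF\to\cP\to\cF\langle r\rangle$ lifts the canonical map $\cF\to\cK$. Such a lift is unique, so it is the transition map of the filtration. Now take the limit over $O$ and use Lemma~\ref{lem:formal}(1).
\end{proof}

\begin{lem}\label{lem:homotopy}
Let $X_0$ be smooth over $k$ and representable over $BT$, and let $X_1\to X_0$ be a torsor under a vector bundle. Then $\Fil^*K(X_0)\to\Fil^*K(X_1)$ is an equivalence.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:local} we may take $X_0=[Z/T]$ with $Z$ smooth and affine. The torsor is then trivial. The fixed loci of an equivariant vector bundle on $Z$ are vector bundles over the smooth schemes $Z^D$. So the map is an equivalence on graded pieces by Corollary~\ref{cor:chain} and Theorem~\ref{thm:input}(5), and both filtrations are complete.
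\end{proof}

\begin{cor}\label{cor:reduction}
Theorem~\ref{thm:torus} implies Theorem~\ref{thm:main}.
\end{cor}

\begin{proof}
We have already obtained (3). For (1) and (2), Theorem~\ref{thm:local} lets us assume that $X$ is representable over $B\GL_n$. Let $V$ be the corresponding bundle and $T\subset\GL_n$ the diagonal torus. It suffices to prove that
\begin{equation}\label{eq:flag}
K\text{ descends on }\Fl(V),\text{ and }\Fil^*K(\Fl(V))\text{ is bounded.}
\end{equation}
Indeed, $K$ descends on each $\Fl(V|_O)$, and push-forward makes $K$ a retract of $K(-\times_X\Fl(V))$. So Lemma~\ref{lem:retract} gives (1), and Proposition~\ref{prop:transfer} gives (2).

Suppose that $X$ is nice. A stabilizer of $\Fl(V)$ is a nice subgroup of a Borel subgroup, so it meets the unipotent radical trivially. Thus the graded pieces of the universal flag define a representable map $\Fl(V)\to BT$, and \eqref{eq:flag} follows.

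Suppose that $X$ is smooth. The map $X'=X\times_{B\GL_n}BT\to\Fl(V)$ is a composite of torsors under vector bundles. Vector bundles on an orbit have no higher cohomology, so every map from an orbit to $\Fl(V)$ lifts to $X'$. If $X'_\bullet$ is the \v Cech nerve, Lemma~\ref{lem:formal}(2) gives
\[
\Fil^*K(\Fl(V))=\Tot\Fil^*K(X'_\bullet).
\]
Each $X'_s$ is smooth and representable over $BT$. By Lemma~\ref{lem:homotopy} the cosimplicial object is constant, so $\Fil^*K(\Fl(V))=\Fil^*K(X')$. Also $K(\Fl(V))=K(X')$ by homotopy invariance. Thus \eqref{eq:flag} follows from the corresponding statement for $X'$.
\end{proof}

\section{The case of the torus}\label{sec:torus}

Let $Z=\Spec A$ be an affine $T$-scheme and $X=[Z/T]$. We prove the two assertions of Theorem~\ref{thm:torus} in turn.

\begin{prop}
$K$ descends on $X$.
\end{prop}

\begin{proof}
We prove this under the assumption that $A$ has a unit of weight $\chi$ for every $\chi\in\Lambda_D$, by noetherian induction on the subgroup $D$. For $D=T$ the assumption is empty. Let $\Sigma\subset K_0(BT)$ be the multiplicative set generated by the $1-\chi$ with $\chi\notin\Lambda_D$. Consider the $K(BT)$-module
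\[
\Delta(X)=\fib(K(X)\to K^\natural(X)).
\]

\emph{The elements of $\Sigma$ act invertibly on $\Delta(X)$.} Let $\chi\notin\Lambda_D$, and let $X'\to X$ be the $\G_m$-torsor of $\chi$. The graded algebra defining $X'$ has units of all weights in $\Lambda_D+\ZZ\chi$. The same is true of $O\times_XX'$ when $O$ comes from a $T$-orbit over $Z$. By induction, $K$ descends on all these stacks. By Lemma~\ref{lem:bass}, $K/(1-\chi)$ is a retract of $K(-\times_XX')$. Lemma~\ref{lem:retract} now gives $\Delta(X)/(1-\chi)=0$.

Call a $K(BT)$-module $N$ \emph{$\Sigma$-complete} if $\Hom_{K(BT)}(K(BT)[\Sigma^{-1}],N)=0$. Such modules are closed under limits and extensions. As $\Sigma$ is countable, this mapping spectrum is the limit of a tower $\dots\to N\to N$ in which each element of $\Sigma$ occurs infinitely often as a transition map. So $N$ is $\Sigma$-complete if each $\pi_nN$ is killed by some element of $\Sigma$. A $\Sigma$-complete module on which $\Sigma$ acts invertibly is zero. It therefore remains to prove the following.

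\emph{$\Delta(X)$ is $\Sigma$-complete.} Put $X^D=[Z^D/T]$. The coordinate ring of $Z^D$ is $\Lambda_D$-graded and has a unit of each weight. So $X^D$ is a finite disjoint union of orbits, and $\Delta(X^D)=0$. The fibre of $K(X)\to K(X^D)$ is $\Sigma$-complete by Proposition~\ref{prop:conc}. We must show the same for the fibre of $K^\natural(X)\to K^\natural(X^D)$.

Every $T$-orbit over $Z$ has stabilizer contained in $D$, and $h_{Z^D}\to h_Z$ is an equivalence on those with stabilizer $D$. Let $u$ be the union of the presheaves $u_{D'}$ for $D'\subsetneq D$. Evaluating on each $T$-orbit, we see that $h_Z$ is the pushout of $h_{Z^D}$ and $h_Z\times u$ along $h_{Z^D}\times u$. So the fibre in question is a limit of modules $K(O)$, where $O$ has stabilizer $D'\subsetneq D$. For such an $O$, choose $\chi\in\Lambda_{D'}\setminus\Lambda_D$. The line bundle $\chi$ comes from the affine base of $O$, so $1-\chi$ is nilpotent in $K_0(O)$. Hence $K(O)$ is $\Sigma$-complete, and so is the limit.
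\end{proof}

Proposition~\ref{prop:layers} gives boundedness when $A$ has finitely many cells. A singular ring usually needs infinitely many cells, of infinitely many weights. We approximate it by finite ones, using an estimate which is uniform in $j$.

\begin{lem}\label{lem:uniform}
Let $A\to B$ be a map of graded algebras with $n$-connective fibre, $n\ge1$. Then the fibre of
\[
\gr^jK([\Spec A/T])\to\gr^jK([\Spec B/T])
\]
is $(n-5)$-connective for every $j$.
\end{lem}

\begin{proof}
Write the countable set of all subgroups as an increasing union of finite sets, each closed under $(D,D')\mapsto DD'$. By Corollary~\ref{cor:chain}, $\gr^jK$ is the sequential limit of the limits over chains in these finite sets. A sequential limit lowers connectivity by at most one. So we fix one such set $\cL$ and $D\in\cL$, and show that
\[
\Psi(A\to B):=\fib\bigl(\Phi^j_D(\Spec A)\to\Phi^j_D(\Spec B)\bigr)
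\]
is $(n-4)$-connective. This functor is defined on all maps of graded algebras with $1$-connective fibre, with no finiteness condition. It commutes with sifted colimits, by the graded form of Theorem~\ref{thm:input}(4).

Let $n=1$. Write $I$ for the fibre of $A\to B$. The functors $\Omega^\infty A_\chi$ and $\Omega^\infty(I_\chi[-1])$ are jointly conservative and preserve sifted colimits. They are corepresented by $k[x]\to k[x]$ and $k[\epsilon]\to k$, where $x$ and $\epsilon$ are free generators of weight $\chi$ in homological degrees $0$ and $1$. So the category of such maps is generated under sifted colimits by the maps
\[
k[x_1,\dots,x_a,\epsilon_1,\dots,\epsilon_b]\to k[x_1,\dots,x_a],
\]
and it is enough to treat one of these.

For a subgroup $D'$, let $J(D')$ be the set of generators $x_i,\epsilon_i$ with weight in $\Lambda_{D'}$. For $J\subset J(D)$, let $N(J)$ be the homotopy groups of the relative term of $M^j([-/(T/D)])$ for the map above, formed with the generators in $J$ only. The operations of setting one generator to zero are commuting idempotents. Hence
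\[
N(J)=\bigoplus_{J'\subset J}N_{J'}
\]
for certain graded groups $N_{J'}$, and the restriction maps are the projections. So the diagram $D'\mapsto N(J(D'))$ on $\cL_{>D}$ is a direct sum, over $J'$, of diagrams which are constant on the downward closed set $\{D':J'\subset J(D')\}$ and zero elsewhere. This set is closed under products, so it is empty or has a largest element. Thus the higher limits vanish, and $N(J(D))$ maps onto the limit. Consequently $\pi_*\Psi$ injects into $N(J(D))$, which vanishes below degree $-3$. This settles $n=1$.

Let $n\ge2$, and let $A_\bullet$ be the \v Cech nerve of $A\to B$. The diagonal $A\to A_s$ has $(n-1)$-connective fibre, and
\[
\Psi(A\to B)=|\Psi(A\to A_\bullet)|.
\]
By induction the terms on the right are $(n-5)$-connective, and the term in simplicial degree zero vanishes. So the realization is $(n-4)$-connective.
\end{proof}

\begin{prop}
$\Fil^*K(X)$ is bounded.
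\end{prop}

\begin{proof}
Given $n\ge1$, choose a graded algebra $A'$ with finitely many cells and a map $A'\to A$ with $n$-connective fibre. By Proposition~\ref{prop:layers}, $\gr^*K([\Spec A'/T])$ is bounded. By Lemma~\ref{lem:uniform}, $\gr^jK(X)$ is then $(n-4)$-connective for all large $j$. So $\gr^*K(X)$ is bounded, and the filtration is complete.
\end{proof}

This proves Theorem~\ref{thm:torus} and, by Corollary~\ref{cor:reduction}, Theorem~\ref{thm:main}.

\end{document}
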